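\documentclass[12pt]{article}
\usepackage[a4paper,margin=2.5cm]{geometry}
\usepackage{amsmath,amssymb,amsthm}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\DeclareMathOperator{\Ric}{Ric}
\DeclareMathOperator{\Rm}{Rm}
\newcommand{\cL}{\mathcal L}
\newcommand{\cG}{\mathcal G}
\newcommand{\eps}{\varepsilon}
\newcommand{\del}{\partial}
\newcommand{\gl}{g_{\mathrm{loc}}}

\title{Ricci flow out of conical singularities\\ along arbitrary expanders}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Gianniotis and Schulze showed that Ricci flow smooths out isolated singularities modelled on positively curved cones. Using a Gaussian local maximum principle, we show that any asymptotically conical gradient expander, stable or not, can serve as the local model, provided that it is nondegenerate or that the metric approaches its cone at the rate $o(|\log r|^{-2})$.
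\end{abstract}

\section{Introduction}

Throughout, a \emph{Ricci flow} is a smooth family of metrics on an $n$-manifold solving
\[
\del_tg(t)=-2\Ric(g(t)).
\]
From dimension four onwards, the space left behind at a singular time can have cone points \cite{FIK03,Sto22}. To continue the flow one must start it from such a space, and the expected local model is an expanding soliton coming out of the cone.

For a closed connected Riemannian manifold $(X,g_X)$, let $C(X)=(0,\infty)\times X$, with metric $g_c=dr^2+r^2g_X$ and connection $\nabla_c$.

\begin{definition}\label{def:cone}
A compact metric space $Z$ has \emph{isolated conical singularities} at finitely many points $z_i$ if the following holds. It is the completion of a Riemannian manifold $(Z^\circ,g_Z)$, where $Z^\circ=Z\setminus\{z_i\}$, and a punctured neighbourhood of each $z_i$ is identified with $(0,r_*]\times X_i\subset C(X_i)$ so that
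\[
m_i(\lambda):=\sup_{0<r\le\lambda}\ \sum_{j=0}^3r^j\,|\nabla_c^j(g_Z-g_c)|\longrightarrow0\qquad\text{as }\lambda\searrow0.
\]
\end{definition}

\begin{definition}\label{def:exp}
An \emph{expander} is a complete connected manifold $(N,g_N)$ with a function $f$ such that $\nabla^2f=\Ric+\frac12g_N$. It is \emph{asymptotic to} $C(X)$ if the complement of a compact set is identified with $(r_1,\infty)\times X$ so that
\[
\nabla f=\tfrac12r\del_r,\qquad|\nabla_c^j(g_N-g_c)|\le C_jr^{-2-j}\quad\text{for all }j\geq0.
\]
It is \emph{nondegenerate} if the operator $\cL v=\Delta v+\nabla_{\nabla f}v+2\Rm(v)$ on symmetric $2$-tensors has no kernel in $L^2(e^fd\mu)$. Here $\Rm(g_N)$, as an action on tensors, is normalised to send $g_N$ to $\Ric$.
\end{definition}

Such coordinates exist whenever the curvature and its derivatives decay at the conical rate \cite{CDS24}. The basic existence theorem for these spaces is the following, in which Definition \ref{def:cone} is taken with four derivatives.

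\begin{theorem}[Gianniotis--Schulze {\cite[Theorem 1.1]{GS18}}]\label{thm:GS}
Suppose that $Z$ has isolated conical singularities, and that each link $X_i$ is a sphere whose curvature operator is at least $1$, but not identically $1$. Then there is a Ricci flow $(g(t))_{t\in(0,T]}$ on a closed manifold, with $|\Rm|\le C/t$, which converges to $Z$ as $t\searrow0$ in the Gromov--Hausdorff sense, and smoothly away from the $z_i$. Its blow-up at $z_i$ is the non-negatively curved expander asymptotic to $C(X_i)$.
\end{theorem}

The curvature assumption is used twice. It provides an expander \cite{Der16}, and it makes that expander stable \cite{DL17}. Lavoyer \cite{Lav23} extended the result to positively curved edges along a curve, and the K\"ahler case is studied in \cite{CHL26}. Meanwhile, many expanders have been found with no sign on the curvature operator \cite{FIK03,CDS24,AK22}. Most notably, with a view to flowing through four-dimensional singularities, Bamler and Chen \cite{BC23} showed that every cone over $S^3$ with non-negative scalar curvature has one. Their degree argument does not give stability.

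This raises the question of whether an arbitrary expander can be used to resolve a conical singularity of a compact space. To our knowledge the question has been open. We answer it as follows, writing $R$ for scalar curvature.

\begin{theorem}\label{thm:main}
Suppose that $Z$ has isolated conical singularities, and let $N_i$ be an expander asymptotic to $C(X_i)$. Assume that for each $i$, at least one of the following holds:
\begin{enumerate}
\item[(i)] $m_i(\lambda)=o(|\log\lambda|^{-2})$ as $\lambda\searrow0$;
\item[(ii)] $N_i$ is nondegenerate.
\end{enumerate}
Then there is a closed manifold $M$, containing $Z^\circ$ as an open set, and a Ricci flow $(g(t))_{t\in(0,T]}$ on $M$ with the following properties.
\begin{enumerate}
\item[(a)] The flow extends smoothly to $Z^\circ\times[0,T]$ with $g(0)=g_Z$, and $(M,g(t))\to Z$ in the Gromov--Hausdorff sense as $t\searrow0$.
\item[(b)] We have $|\Rm|\le C(r^2+t)^{-1}$. Here $r$ is continuous on $M$, vanishes exactly on $M\setminus Z^\circ$, and is the radial coordinate near each $z_i$.
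\item[(c)] There are points $p_i(t)$ tending to $z_i$ such that $(M,t^{-1}g(t),p_i(t))$ converges to $N_i$ in the smooth pointed sense as $t\searrow0$.
\item[(d)] If $n\ge3$, $R(g_Z)\ge\sigma$ for a constant $\sigma$, and each $N_i$ has $R\ge0$, then $R(g(t))\ge\sigma$ for all $t$.
\end{enumerate}
\end{theorem}

\begin{remark}
Condition (i) holds if $g_Z$ approaches the cone at any polynomial rate, and then nothing is asked of the expander. Condition (ii) requires no rate, and allows any number of unstable directions. It covers positively curved expanders, whose nondegeneracy is part of the construction in \cite{Der16}.
\end{remark}

\begin{remark}
By (c), non-isometric expanders with the same cone, such as those of \cite{AK22}, lead to different flows. For uniqueness from singular initial data under curvature assumptions, see \cite{FLS26}.
\end{remark}

In dimension four, the expanders can be removed from the hypotheses.

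\begin{corollary}\label{cor:4d}
Let $Z$ be four-dimensional, with isolated conical singularities which satisfy (i) and whose links are diffeomorphic to $S^3$. If $R(g_Z)\ge\sigma$, then there is a Ricci flow on a closed $4$-manifold which satisfies (a) and (b), and has $R\ge\sigma$.
\end{corollary}

Our starting point is the local maximum principle. Lee and Tam \cite{LT22} showed that a subsolution which starts non-positive on a ball is $O(t^\ell)$ at its centre for every $\ell$, even with a potential of size $\alpha/t$. Flower \cite[Theorem 4.1]{Flo26} improved this to the Gaussian rate $e^{-c/t}$, for potentials as large as $\alpha t^{-\gamma}$ with $\gamma<2$. We use this mechanism to construct flows. An error made away from the singular set arrives there with size $e^{-c/t}$, while the curvature can amplify it only by $e^{o(1/t)}$. As a result, the existence of a flow is a local question near the singular set.

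\begin{theorem}\label{thm:glue}
Let $M$ be a closed manifold, let $\Sigma\subset U\subset M$ with $\Sigma$ compact and $U$ open, and let $g_0$ be a smooth metric on $M\setminus\Sigma$. Let $(g_U(t))_{t\in(0,T]}$ be a (possibly incomplete) Ricci flow on $U$ with
\[
|\Rm|\le\alpha t^{-\gamma}\qquad\text{for some }\alpha>0,\ \gamma<2,
\]
which extends smoothly to $(U\setminus\Sigma)\times[0,T]$ with $g_U(0)=g_0$.

Then for each compact $K\subset U$, there are $c,T'>0$ and a Ricci flow $(g(t))_{t\in(0,T']}$ on $M$ which extends smoothly to $(M\setminus\Sigma)\times[0,T']$ with $g(0)=g_0$, and satisfies
\[
|\nabla^j(g(t)-g_U(t))|_{g_U(t)}\le C_je^{-c/t}\qquad\text{on }K,\text{ for all }j\ge0.
\]
\end{theorem}

\begin{remark}
The set $\Sigma$ is arbitrary, and $g_U$ need not be stable, self-similar or non-collapsed. When $\gamma=1$, a polynomial barrier would already give existence. The Gaussian barrier gives the exponential error and the range $\gamma<2$.
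\end{remark}

The local flow needed for Theorem \ref{thm:main} is built on the expander. The unstable modes decay like $e^{-cr^2/t}$, so we may choose them freely without changing the initial metric, and we prescribe them at the final time. This is the classical Lyapunov--Perron method. Localising unstable self-similar solutions is also the theme of Jia--\v Sver\'ak \cite{JS15} for Navier--Stokes and of Stolarski \cite{Sto22} for Ricci shrinkers. For mean curvature flow out of conical singularities, see \cite{CDHS24}. Exponential closeness of two given Ricci flows with the same initial data appears in \cite{DSS22}.

We do not treat degenerate expanders at rates slower than (i). Heuristically, some rate is needed there. Along a kernel direction one expects an equation such as $y'=y^2+b\tau^{-2}$, where $\tau=\log t$, and this has a solution near $\tau=-\infty$ only if $b\le1/4$. We do not prove that (i) is sharp.

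The paper is organised as follows. In \S\ref{sec:cutoff} we prove the maximum principle in the form that we need. In \S\ref{sec:existing} we recall facts about the Ricci--DeTurck flow and about expanders. In \S\ref{sec:main} we prove Theorem \ref{thm:glue}, construct the local flow (Theorem \ref{thm:local}), and deduce Theorem \ref{thm:main}.

\subsection{AI usage}
This paper, including its proofs, was written by an AI system.

\section{Gaussian cutoff functions}\label{sec:cutoff}

In our setting the cutoff only has to vary where the geometry is smooth up to $t=0$. This allows a short direct proof of the following analogue of \cite[Theorem 4.1]{Flo26}.

\begin{lemma}\label{lem:MP}
Let $M$ be closed and $\Sigma\subset M$ compact. Let $(\bar g(t))_{t\in(0,T]}$ be a smooth family of metrics on $M$ which extends smoothly to $(M\setminus\Sigma)\times[0,T]$. Let $\eta\in C^\infty(M;[0,1])$ equal $1$ near $\Sigma$, and let $C_0>0$, $\gamma<2$. Then there are $a,T'>0$ such that the following holds.

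Suppose that $0<s<s'\le T'$, and that $u\ge0$ is smooth on $M\times[s,s']$ with $u(\cdot,s)=0$. Suppose that
\[
Pu:=(\del_t-b^{ij}\nabla_i\nabla_j)u\le C_0\big(1+t^{-\gamma}\mathbf 1_{\{\eta=1\}}\big)u+C_0\mathbf 1_{\{\eta=0\}}\sqrt u,
\]
where $\nabla$ is the connection of $\bar g(t)$ and $0\le b\le2\bar g^{-1}$. Then
\[
u\le B:=4C_0^2t^2\exp(-a\eta^2/t).
\]
\end{lemma}

\begin{proof}
Put $\psi=a\eta^2$. Since $d\eta$ is supported in a compact subset of $M\setminus\Sigma$, we may choose $a$ so small that $2|\nabla\psi|^2\le\psi/2$ and $|b^{ij}\nabla_i\nabla_j\psi|\le1/2$ for all $t$ and all admissible $b$. Then
\[
\frac{PB}B=\frac2t+\frac{\psi}{t^2}+\frac{b^{ij}\nabla_i\nabla_j\psi}t-\frac{b^{ij}\nabla_i\psi\nabla_j\psi}{t^2}\ge\frac3{2t}+\frac\psi{2t^2}.
\]
As $\gamma<2$, we may choose $T'$ so that $C_0(1+t^{-\gamma}\mathbf 1_{\{\eta=1\}})\le\frac1{2t}+\frac\psi{2t^2}$ for $t\le T'$.

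At time $s$ we have $u<B$. At a first point where $u=B$, we would have $Pu\ge PB$, and so
\[
B/t\le C_0\mathbf 1_{\{\eta=0\}}\sqrt B.
\]
This is impossible where $\eta>0$. Where $\eta=0$ it reads $4C_0^2t\le2C_0^2t$, which is also impossible.
\end{proof}

\section{Existing results}\label{sec:existing}

Given a background family $\bar g(t)$, the \emph{Ricci--DeTurck flow} is
\begin{equation}\label{eq:DT}
\del_t\hat g=-2\Ric(\hat g)+\mathrm{Lie}_W\hat g,\qquad W^k=\hat g^{ij}\big(\Gamma^k_{ij}(\hat g)-\Gamma^k_{ij}(\bar g)\big).
\end{equation}
If diffeomorphisms $\Phi_t$ satisfy $\del_t\Phi_t=-W\circ\Phi_t$, then $\Phi_t^*\hat g(t)$ is a Ricci flow. Write $h=\hat g-\bar g$ and $E=\del_t\bar g+2\Ric(\bar g)$, and take norms, derivatives and curvature with respect to $\bar g$. By \cite[Lemma 2.1]{Shi89},
\[
\del_th=\hat g^{ab}\nabla_a\nabla_bh+\nabla h*\nabla h+\Rm*h-E,
\]
where the contractions $*$ have coefficients depending smoothly on $h$. Hence there is $\eps=\eps(n)\in(0,1/2)$ such that if $|h|\le\eps$, then
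\begin{equation}\label{eq:h2}
(\del_t-\hat g^{ab}\nabla_a\nabla_b)|h|^2\le C_n\big(|\Rm|+|\del_t\bar g|\big)|h|^2+2|E||h|.
\end{equation}
If $\bar g$ is itself a Ricci flow, then \eqref{eq:DT} takes the form
\begin{equation}\label{eq:Q}
(\del_t-\Delta_L)h=Q(h),\qquad Q(h)=h*\nabla^2h+\nabla h*\nabla h+\Rm*h*h,
\end{equation}
where $\Delta_L$ is the Lichnerowicz Laplacian.

After decreasing $\eps$, we have the standard interior estimates of Shi and Simon \cite{Shi89,Sim02}. See \cite[\S2]{Lee25} for their proof with an evolving background.

\begin{lemma}\label{lem:int}
Suppose that $B_{\bar g(t)}(x,2\ell)$ is relatively compact, and that on $B_{\bar g(t)}(x,2\ell)\times[t-\ell^2,t]$ we have $|h|\le\eps$ and
\[
\ell^{2+j}\big(|\nabla^j\Rm|+|\nabla^j\del_t\bar g|\big)\le\Lambda_j\qquad\text{for all }j\ge0.
\]
Then $\ell^j|\nabla^jh|(x,t)\le C_j(\sup|h|)^{1/2}$, where $C_j$ depends only on $n$, $j$ and the constants $\Lambda_k$. On a closed manifold, the flow continues for as long as $|h|\le\eps$.
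\end{lemma}

The cited estimates bound $\ell^j|\nabla^jh|$ on a smaller ball. The factor $(\sup|h|)^{1/2}$ comes from interpolating between $h$ and $\nabla^{2j}h$. We also need regularity at the initial time.

\begin{lemma}\label{lem:init}
Let $\bar g$ be smooth on $D\times[0,T]$, where $D$ is a coordinate ball. Let $\hat g$ solve \eqref{eq:DT} on $D\times(0,T]$, with
\[
\tfrac12\bar g\le\hat g\le2\bar g,\qquad|\nabla\hat g|+\sqrt t\,|\del_t\hat g|\le\Lambda,
\]
and suppose that $\hat g(0):=\lim_{t\searrow0}\hat g(t)$ is smooth. Then $\hat g$ is smooth on $D\times[0,T]$. On smaller balls, its parabolic $C^{2+1/2}$ norm is bounded in terms of $\Lambda$, $\bar g$ and the $C^3$ norm of $\hat g(0)$.
\end{lemma}

\begin{proof}
Let $y$ be a component of $\hat g-\hat g(0)$, multiplied by a spatial cutoff. Then $(\del_t-\hat g^{ab}\del_a\del_b)y$ is bounded, the coefficients are H\"older continuous up to $t=0$, and $y$ vanishes on the parabolic boundary. By the maximum principle, $y$ is the $W^{2,1}_p$ solution of this problem, for every finite $p$. So $\nabla\hat g$ is H\"older continuous up to $t=0$, with any parabolic exponent less than $1$. Schauder theory gives the rest \cite[Chapter IV]{LSU68}.
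\end{proof}

Now let $(N,g_N,f)$ be an expander asymptotic to $C(X)$. The soliton identities say that $\Delta f=R+n/2$, and that $|\nabla f|^2+R-f$ is constant. So $f=r^2/4+O(1)$ on the end, and after adding a constant we have
\begin{equation}\label{eq:sol}
f\ge1,\qquad|\nabla f|^2=f+O(1),\qquad\Delta f=O(1),\qquad|\Rm|=O(1/f).
\end{equation}
Let $\phi_t$ be generated by $-\nabla f/t$, with $\phi_1=\mathrm{id}$. Then $g_e(t):=t\phi_t^*g_N$ is a Ricci flow for $t>0$. Put
\[
w=\sqrt{f\circ\phi_t}\ \ge1,\qquad\rho=2\sqrt t\,w.
\]

\begin{lemma}\label{lem:exp}
After increasing $r_1\geq1$, the following hold for the flow $g_e(t)$.
\begin{enumerate}
\item[(a)] The conical coordinates extend to identify $C(X)$ with an open set $N^\circ\subset N$ with compact complement. On $\{r\ge r_1\sqrt t\}$ we have $\frac12g_c\le g_e\le2g_c$ and $|\nabla_c^j(g_e-g_c)|\le C_jtr^{-2-j}$. In particular, $g_e$ extends smoothly to $t=0$ on $N^\circ$.
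\item[(b)] With $r:=0$ outside $N^\circ$, we have
\[
|\rho-r|\le C\sqrt t,\qquad|\nabla\rho|+\sqrt t\,|\del_t\rho|\le C,\qquad|\Rm|\le C\rho^{-2}.
\]
\item[(c)] The set $\{\rho\le\lambda\}$ has volume at most $C\lambda^n$. Any two of its points are joined in $\{\rho\le C\lambda\}$ by a path of length at most $C\lambda$.
\item[(d)] The operator $\cL$ is self-adjoint on $L^2(e^fd\mu)$, is bounded above, and has discrete spectrum.
\item[(e)] If $h=t\phi_t^*v(\tau)$ with $\tau=\log t$, then $|h|_{g_e}=|v|_{g_N}\circ\phi_t$ and
\[
(\del_t-\Delta_L)h=\phi_t^*(\del_\tau v-\cL v).
\]
\end{enumerate}
\end{lemma}

\begin{proof}
On the end, $\phi_t(r,\theta)=(r/\sqrt t,\theta)$ for $t\le1$, and we extend the coordinates so that this holds for all $r$ and $t$. Then (a)--(c) follow by scaling from Definition \ref{def:exp} and \eqref{eq:sol}, using $\del_t\rho^2=4(f-|\nabla f|^2)\circ\phi_t$. For (d), note that
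\[
e^{f/2}\cL e^{-f/2}=\Delta+2\Rm-\tfrac14|\nabla f|^2-\tfrac12\Delta f,
\]
and that the potential tends to $-\infty$. For (e), the soliton equation gives $\Delta_Lv+\mathrm{Lie}_{\nabla f}v-v=\cL v$.
\end{proof}

\section{Main result}\label{sec:main}

We begin with the gluing theorem.

\begin{proof}[Proof of Theorem \ref{thm:glue}]
We may assume that $\gamma\in(1,2)$, $T\le1$ and $\Sigma\subset K$. Let $K'\subset U$ be a compact neighbourhood of $K$. Choose $\eta,\chi\in C_c^\infty(U;[0,1])$ with $\eta=1$ near $K'$ and $\chi=1$ near the support of $\eta$, and set
\[
\bar g(t)=\chi g_U(t)+(1-\chi)g_0.
\]
This family is smooth on $(M\setminus\Sigma)\times[0,T]$, with $\bar g(0)=g_0$. Its error $E$ is bounded and vanishes on the support of $\eta$, and
\[
|\Rm|+|\del_t\bar g|\le C\big(1+t^{-\gamma}\mathbf 1_{\{\eta=1\}}\big).
\]
A path from $K'$ to $\{\eta<1\}$ crosses a fixed compact region of $M\setminus\Sigma$, so its $\bar g(t)$-length is bounded below independently of $t$. Shi's local derivative estimates for Ricci flow therefore give
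\begin{equation}\label{eq:shi}
|\nabla^j\Rm|+|\nabla^j\del_t\bar g|\le C_jt^{-2-j}\qquad\text{on }M.
\end{equation}
Thus for small $t$ we may use Lemma \ref{lem:int} with $\ell=t$ at every point. On compact subsets of $M\setminus\Sigma$ we may also use it with $\ell=\sqrt t/2$.

\medskip\noindent\textbf{Step 1: solving the Ricci--DeTurck flow.}
For small $s>0$, solve \eqref{eq:DT} starting from $\bar g(s)$ at time $s$. By \eqref{eq:h2} and Lemma \ref{lem:MP} applied to $u=|h|^2$, we have
\begin{equation}\label{eq:gauss}
|h|\le Ct\exp\big(-a\eta^2/(2t)\big)
\end{equation}
for as long as $|h|\le\eps$ and $t\le T'$. The constants do not depend on $s$. Decrease $T'$ so that $CT'<\eps$. Then each of these solutions exists up to time $T'$. By Lemma \ref{lem:int}, along a sequence $s\searrow0$ they converge to a solution $\hat g=\bar g+h$ on $M\times(0,T']$ which satisfies \eqref{eq:gauss}.

On compact subsets of $M\setminus\Sigma$, Lemma \ref{lem:int} gives $|\nabla h|\le C$ and $|\nabla^2h|\le Ct^{-1/2}$, and so $|\del_th|\le Ct^{-1/2}$. By Lemma \ref{lem:init}, $\hat g$ is smooth on $(M\setminus\Sigma)\times[0,T']$, with $\hat g(0)=g_0$. On $K'$, Lemma \ref{lem:int} gives
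\begin{equation}\label{eq:gauss2}
|\nabla^jh|\le C_jt^{-j}e^{-a/(4t)}.
\end{equation}

\medskip\noindent\textbf{Step 2: returning to Ricci flow.}
Fix a finite atlas of $M$. Integrating the bound $|\del_t\bar g|\le Ct^{-\gamma}$ from time $T$ shows that the components of $\bar g(t)$ and of its inverse are at most $C\exp(Ct^{1-\gamma})$. Next we integrate $\del_t\Gamma=\bar g^{-1}*\nabla\del_t\bar g$ and its derivatives, using \eqref{eq:shi}. By induction, each coordinate derivative of $\bar g(t)$ obeys a bound of the same form, and so is at most $e^{o(1/t)}$.

By \eqref{eq:gauss2}, every spatial coordinate derivative of $h$ and of $W$ is therefore $O(e^{-a/(5t)})$ on $K'$. The same holds for time derivatives, by the equations for $\bar g$ and $\hat g$. Together with Step 1, this shows that $W$ extends smoothly to all of $M\times[0,T']$.

Let $\del_t\Phi_t=-W\circ\Phi_t$ with $\Phi_0=\mathrm{id}$, and set $g(t)=\Phi_t^*\hat g(t)$. This is a Ricci flow on $M$ which attains $g_0$ smoothly on $M\setminus\Sigma$. On $K$, every derivative of $\Phi_t-\mathrm{id}$ is $O(e^{-a/(5t)})$, and for small $t$ we have
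\[
g-g_U=\Phi_t^*h+(\Phi_t^*g_U-g_U).
\]
The derivatives of $g_U$ and the change of norm only cost factors $e^{o(1/t)}$. The estimate follows with $c=a/6$.
\end{proof}

We now fix an expander $N$ asymptotic to $C(X)$, and work with the background $g_e(t)$ for $t\in(0,1]$. Choose $\kappa\in(0,1/8]$ such that every nonzero eigenvalue of $\cL$ has modulus at least $2\kappa$.

\begin{definition}
Two smooth functions $\omega,\Omega:(0,1]\to(0,1]$ which tend to zero as $t\searrow0$ form an \emph{admissible pair} if
\[
t|\omega'|\le\kappa\omega,\qquad t|\Omega'|\le\kappa\Omega,\qquad\Omega^2\le\omega\le\Omega,
\]
and if, in the case where $N$ is degenerate, $\int_0^t\omega(s)\,\frac{ds}s\le\Omega(t)$.
\end{definition}

Consider the cylinders
\[
\mathcal P(x,t)=B_{g_e(t)}(x,\sqrt t)\times[t/2,t],\qquad\mathcal P'(x,t)=B_{g_e(t)}(x,2\sqrt t)\times[t/4,t].
\]
After parabolic rescaling by $t^{-1}$, they have uniformly bounded geometry. By Lemma \ref{lem:exp}(b), each of $w$, $\omega$, $\Omega$ varies by a bounded factor on $\mathcal P'(x,t)$. For a symmetric $2$-tensor field $u$ and $j\in\{0,2\}$, let $[u]_j(x,t)$ be the parabolic $C^{j+1/2}$ norm of $u$ on $\mathcal P(x,t)$, where $u$ and the metric are both rescaled in this way. Define Banach spaces by the norms
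\[
\|F\|_{\mathcal Y}=\sup\frac{[tF]_0}{\omega w^{-1}},\qquad\|h\|_{\mathcal X}=\sup\frac{[h]_2}{\Theta},\qquad\Theta:=\omega w^{-1}+\Omega w^{-2}.
\]

\begin{lemma}\label{lem:lin}
For each admissible pair, there is a bounded linear map $\cG:\mathcal Y\to\mathcal X$ such that $(\del_t-\Delta_L)\cG F=F$ on $N\times(0,1]$.
\end{lemma}

\begin{proof}
Suppose that $\|F\|_{\mathcal Y}\le1$, and write $F=\phi_t^*G(\tau)$. We regard $\omega$ and $\Omega$ as functions of $\tau\in(-\infty,0]$. By Lemma \ref{lem:exp}(e), we must solve
\[
(\del_\tau-\cL)v=G,\qquad\text{where }|G|\le\omega f^{-1/2}.
\]

\medskip\noindent\textbf{Step 1: damping the core.}
Write $\Delta_f=\Delta+\nabla_{\nabla f}$, and choose $c_n$ with $|2\Rm(v)|\le c_n|\Rm||v|$. By \eqref{eq:sol},
\[
(\Delta_f+c_n|\Rm|)f^{-1/2}\le\big(-\tfrac12+C/f\big)f^{-1/2}.
\]
Since $f$ is proper, there is $q\in C_c^\infty(N)$ with $q\ge\max\{0,C/f-\frac18\}$. For any positive function $\theta(\tau)$ with $|\theta'|\le\theta/8$, we then have
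\begin{equation}\label{eq:barrier}
(\del_\tau-\Delta_f-c_n|\Rm|+q)(\theta f^{-1/2})\ge\tfrac14\theta f^{-1/2}.
\end{equation}
Solve $(\del_\tau-\cL+q)v=G$ on $\{f\le j\}\times[-j,0]$, with zero initial and boundary values. Kato's inequality and \eqref{eq:barrier} with $\theta=\omega$ give $|v|\le4\omega f^{-1/2}$. Letting $j\to\infty$ along a subsequence, we obtain $v_0$ on $N\times(-\infty,0]$ with
\[
(\del_\tau-\cL+q)v_0=G,\qquad|v_0|\le4\omega f^{-1/2}.
\]
There is only one solution which is $O(f^{-1/2})$ uniformly in $\tau$. Indeed, put $\Lambda=c_n\sup|\Rm|$. By the maximum principle on $\{f\le j\}\times[s,0]$, the difference of two such solutions is bounded by
\[
Ce^{-(\tau-s)/8}f^{-1/2}+Cj^{-1/2}e^{\Lambda(\tau-s)}.
\]
Let $j\to\infty$ and then $s\to-\infty$. It follows that $v_0$ depends linearly on $G$.

\medskip\noindent\textbf{Step 2: removing the damping.}
The tensor $H=qv_0$ has fixed compact support, so its norm in $L^2(e^fd\mu)$ is at most $C\omega(\tau)$. Let $\Pi_+$ be the projection onto the finite-dimensional span of the eigentensors of $\cL$ with positive eigenvalue. Set
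\[
v_1(\tau)=\int_{-\infty}^\tau e^{(\tau-s)\cL}(1-\Pi_+)H(s)\,ds-\int_\tau^0e^{(\tau-s)\cL}\Pi_+H(s)\,ds.
\]
The nonzero eigenvalues contribute at most
\[
C\int_{-\infty}^0e^{-2\kappa|\tau-s|}\omega(s)\,ds\le C\omega(\tau)
\]
to the norm of $v_1(\tau)$. The kernel, if there is one, contributes at most $C\int_{-\infty}^\tau\omega\le C\Omega(\tau)$. Therefore
\[
(\del_\tau-\cL)v_1=qv_0,\qquad\|v_1(\tau)\|_{L^2(e^fd\mu)}\le C\Omega(\tau),
\]
and $v=v_0+v_1$ solves $(\del_\tau-\cL)v=G$.

\medskip\noindent\textbf{Step 3: pointwise bounds.}
Let $h_1=t\phi_t^*v_1$. On $\mathcal P'(x,t)$ we have $w^2\ge cw^2(x,t)$. Because of the weight $e^f$, the rescaled $L^2$ norm of $h_1$ on this cylinder is at most $C\Omega e^{-cw^2(x,t)/2}$. The source term of $h_1$ is, after rescaling, at most $C\omega$, and it vanishes on the cylinder unless $w(x,t)\le C$. The local $L^2$ to $L^\infty$ estimate now gives the Gaussian bound
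\[
|h_1|\le C\Omega e^{-cw^2/2}\le C\Omega w^{-2}.
\]
So $\cG F:=t\phi_t^*v$ satisfies $|\cG F|\le C\Theta$. Interior Schauder estimates on $\mathcal P'(x,t)$ give $[\cG F]_2\le C\Theta$.
\end{proof}

We can now construct the flow near one singular point. We drop the index $i$.

\begin{theorem}\label{thm:local}
Let $g_Z$ be a metric on $(0,r_*]\times X$ with $m(\lambda)\to0$, and assume (i) or (ii) of Theorem \ref{thm:main}. Then there are $r_0>0$, a Ricci flow $(\gl(t))_{t\in(0,1]}$ on $N$, and a continuous proper function $\tilde r:N\to[0,\infty)$ with the following properties.
\begin{enumerate}
\item[(a)] The set $\{\tilde r>0\}$ is identified with $C(X)$ so that $\tilde r=r$. On $\{0<\tilde r<r_0\}$ the flow extends smoothly to $t=0$, with $\gl(0)=g_Z$.
\item[(b)] On $\{\tilde r<r_0\}$ we have $|\Rm|\le C(\tilde r^2+t)^{-1}$. Where also $\tilde r>0$, we have
\[
|R(\gl(t))-R(g_Z)|\le Ct^{1/4}\tilde r^{-5/2}.
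\]
\item[(c)] For $\lambda\ge\sqrt t$, the set $\{\tilde r\le\lambda\}$ has $\gl(t)$-volume at most $C\lambda^n$. Any two of its points are joined in $\{\tilde r\le C\lambda\}$ by a path of length at most $C\lambda$.
\item[(d)] There are points $p(t)$ with $\tilde r(p(t))\le C\sqrt t$ such that $(N,t^{-1}\gl(t),p(t))$ converges to $(N,g_N)$ in the smooth pointed sense as $t\searrow0$.
\end{enumerate}
\end{theorem}

\begin{proof}
\textbf{Step 1: choosing the weights.}
We first find an admissible pair with $m(\lambda)=o(\omega(\lambda^2))$. In case (i), take
\[
\Omega(t)=(2/\kappa+|\log t|)^{-1},\qquad\omega=\Omega^2,
\]
for which $\int_0^t\omega\,\frac{ds}s=\Omega$. In case (ii), choose a bounded, positive, non-decreasing function $\mu$ on $\mathbb R$ such that $\mu(\tau)\to0$ and $m(e^{\tau/2})=o(\mu(\tau))$ as $\tau\to-\infty$. Then take
\[
\Omega(e^\tau)=\omega(e^\tau)=c\int_{\mathbb R}\frac{\mu(s)\,ds}{\cosh(\kappa(\tau-s))}
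\]
with $c>0$ small. This pair is admissible, and $\omega(e^\tau)\ge c'\mu(\tau)$ for some $c'>0$.

\medskip\noindent\textbf{Step 2: solving the Ricci--DeTurck flow.}
Let $\zeta$ be a smooth cutoff which equals $1$ on $[0,1]$ and $0$ on $[2,\infty)$. For small $r_0$, define
\[
k=\zeta(r/r_0)(g_Z-g_c),\qquad\tilde k=\Big(1-\zeta\big(r/(r_1\sqrt t)\big)\Big)k.
\]
We extend $\tilde k$ by zero to $N\times(0,1]$. By Step 1, on the support of $k$ we have
\[
\sum_{j=0}^3r^j|\nabla_c^jk|\le\delta\,\omega(r^2),\qquad\text{where }\delta\to0\text{ as }r_0\to0.
\]
All constants in this step are independent of $r_0$.

On the support of $\tilde k$, the function $r$ is comparable to $\sqrt t\,w$, and $\omega(r^2)\le\omega(t)(r^2/t)^\kappa\le C\omega(t)w$. Put $E_0=\Delta_L\tilde k+Q(\tilde k)-\del_t\tilde k$. By Lemma \ref{lem:exp}(a) and (b), each term of $E_0$ is $O(\delta\omega(r^2)r^{-2})$, with the corresponding H\"older bound. Here we use that $\del_t\tilde k$ is supported where $r$ is comparable to $\sqrt t$. Consequently
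\begin{equation}\label{eq:k}
[\tilde k]_2\le C\delta\min\{1,\omega w\},\qquad\|E_0\|_{\mathcal Y}\le C\delta.
\end{equation}

By \eqref{eq:Q}, the metric $\hat g=g_e+\tilde k+h$ solves \eqref{eq:DT} with background $g_e$ provided that
\begin{equation}\label{eq:fix}
h=\cG\big(E_0+Q(\tilde k+h)-Q(\tilde k)\big).
\end{equation}
Whenever $[u]_2$ and $[u']_2$ are small, the form of $Q$ gives
\[
\big[t(Q(u)-Q(u'))\big]_0\le C\big([u]_2+[u']_2\big)[u-u']_2.
\]
Since $\omega,\Omega\le1\le w$ and $\Omega^2\le\omega$, we also have
\[
\Theta\le2,\qquad\min\{1,\omega w\}\,\Theta\le2\omega w^{-1},\qquad\Theta^2\le4\omega w^{-1}.
\]
So if $\|h\|_{\mathcal X},\|h'\|_{\mathcal X}\le\beta$, with $\beta$ and $\delta$ small, then
\[
\|Q(\tilde k+h)-Q(\tilde k+h')\|_{\mathcal Y}\le C(\delta+\beta)\|h-h'\|_{\mathcal X}.
\]
By Lemma \ref{lem:lin} and \eqref{eq:k}, the right side of \eqref{eq:fix} is a contraction of the ball $\{\|h\|_{\mathcal X}\le C_1\delta\}$, for a fixed large $C_1$ and all small $\delta$. Fix $r_0$ accordingly, and small enough that $|\hat g-g_e|\le\eps$ for the fixed point. Then $\hat g$ is a smooth solution of \eqref{eq:DT} on $N\times(0,1]$, with
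\begin{equation}\label{eq:est}
[\hat g-g_e]_2\le C\min\{1,\Omega w\},\qquad[h]_2\le Cw^{-1}=2C\sqrt t/\rho.
\end{equation}

\medskip\noindent\textbf{Step 3: the initial time.}
Consider the region $\{\lambda/4<r<4\lambda\}$ for $t\le\min\{1,c\lambda^2\}$, where $c$ is small. There $\tilde k=k$. Rescale parabolically so that $\lambda=1$. The background is then smooth up to $t=0$, and $k$ is bounded in $C^3$, uniformly in $\lambda$. By \eqref{eq:est},
\[
|h|\le C\sqrt t,\qquad|\nabla h|+\sqrt t\,|\del_th|\le C.
\]
Lemma \ref{lem:init} shows that $\hat g$ is smooth on $N^\circ\times[0,1]$, with $\hat g(0)=g_c+k$. It also gives
\begin{equation}\label{eq:ann}
\|\hat g\|_{C^{2+1/2}}\le C\quad\text{on the rescaled region }\{\lambda/2<r<2\lambda\},\text{ uniformly for }\lambda\le1.
\end{equation}
In particular, $|\Rm(\hat g)|\le C\rho^{-2}$ where $t\le cr^2$ and $r\le1$. Where $t\ge cr^2$, the same bound follows from \eqref{eq:est}, because $\rho$ is then comparable to $\sqrt t$. For $r\ge1$ and $\rho$ bounded, it follows from smoothness up to $t=0$.

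\medskip\noindent\textbf{Step 4: returning to Ricci flow.}
By \eqref{eq:est}, we have $|W|\le C/\sqrt t$. So $\del_t\Phi_t=-W\circ\Phi_t$ with $\Phi_1=\mathrm{id}$ defines diffeomorphisms of $N$ for $t\in(0,1]$. Set $\gl(t)=\Phi_t^*\hat g(t)$. By Lemma \ref{lem:exp}(b), the derivative of $t\mapsto\rho(\Phi_t(x),t)$ is at most $C/\sqrt t$ in modulus. This function therefore has a limit $\tilde r(x)$ as $t\searrow0$, with
\begin{equation}\label{eq:rr}
|\rho(\Phi_t(x),t)-\tilde r(x)|\le C\sqrt t.
\end{equation}
It follows that $\tilde r$ is continuous and proper, and that $\rho(\Phi_t(x),t)$ is comparable to $\tilde r(x)+\sqrt t$.

If $\tilde r(x)>0$, then for small $t$ the trajectory $\Phi_t(x)$ stays in a compact subset of $N^\circ$. There $W$ is smooth up to $t=0$, so the trajectory extends smoothly to $t=0$. Conversely, each point of $N^\circ$ starts a unique trajectory at $t=0$, and this continues to $t=1$. Hence $\Phi_0:\{\tilde r>0\}\to N^\circ$ is a diffeomorphism with $r\circ\Phi_0=\tilde r$, and $\gl$ attains $\Phi_0^*(g_c+k)$ smoothly. Since $g_c+k=g_Z$ for $r<r_0$, this proves (a).

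The curvature bound in (b) follows from Step 3 and \eqref{eq:rr}. It implies the scalar curvature estimate when $t\ge c\tilde r^2$. When $t\le c\tilde r^2$, rescale so that $\tilde r(x)=1$. By \eqref{eq:ann}, the field $W$ is bounded, so $\Phi_t(x)$ lies within distance $Ct$ of $\Phi_0(x)$. Also $R(\hat g)$ has bounded parabolic $C^{1/2}$ norm. Hence $R(\gl)$ changes at $x$ by at most $Ct^{1/4}$, and scaling back gives (b).

Part (c) follows from Lemma \ref{lem:exp}(c), \eqref{eq:rr} and $\hat g\le2g_e$. Finally, since $\Omega(t)\to0$, \eqref{eq:est} shows that $t^{-1}(\phi_t^{-1})^*\hat g(t)\to g_N$ locally uniformly. By Lemma \ref{lem:int} the convergence is smooth. This gives (d), with $p(t)=\Phi_t^{-1}(\phi_t^{-1}(p))$ for any fixed $p\in N$.
\end{proof}

It remains to glue in these local flows.

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:local} at each $z_i$, and let $r_0$ be the smallest of the resulting radii. Let $U_i=\{\tilde r<r_0\}\subset N_i$ and $\Sigma_i=\{\tilde r=0\}$. Form $M$ by gluing each $U_i$ to $Z^\circ$ along $(0,r_0)\times X_i$. Since $\tilde r$ is continuous and proper, $M$ is a closed manifold, and $M\setminus Z^\circ=\bigcup_i\Sigma_i$. We write $r$ for $\tilde r$, and extend it positively and continuously over the rest of $M$, with $r\ge r_0$ outside the $U_i$.

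Now apply Theorem \ref{thm:glue} with
\[
U=\textstyle\bigcup_iU_i,\qquad\Sigma=\bigcup_i\Sigma_i,\qquad K=\{r\le r_0/2\},\qquad g_0=g_Z,\qquad\gamma=1.
\]
The resulting flow $g(t)$ attains $g_Z$ smoothly on $Z^\circ$. On $K$ it differs from the local flows by $O(e^{-c/t})$ in every $C^j$ norm. So for small $t$, parts (b)--(d) of Theorem \ref{thm:local} hold for $g(t)$ too. This proves (b) and (c).

For (a), fix a small $\lambda>0$, and suppose that $t\le\lambda^2$. In both $(M,g(t))$ and $Z$, the part of $\{r\le\lambda\}$ belonging to each $z_i$ has diameter at most $C\lambda$. Collapsing these finitely many sets to points changes distances by at most $C\lambda$. The first collapsed space converges to the second as $t\searrow0$, because $g(t)\to g_Z$ smoothly on $\{r\ge\lambda\}$. Letting $\lambda\searrow0$ gives the Gromov--Hausdorff convergence.

For (d) we use an integral argument of the kind in \cite{ST18}. Let
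\[
I(t)=\int_M(\sigma-R)_+\,d\mu_{g(t)}.
\]
By Theorem \ref{thm:local}(b), we have $(\sigma-R)_+\le Ct^{1/4}(r+\sqrt t)^{-5/2}$ on $M$. Sum over dyadic values of $r$, using the volume bound in Theorem \ref{thm:local}(c). Since $n>5/2$, this gives $I(t)\le Ct^{1/4}$.

Next we claim that $R\ge-1/(8t)$ for all small $t$. On $\{r\ge\Lambda\sqrt t\}$ this follows from (b), if $\Lambda$ is large. By Theorem \ref{thm:local}(c), the rest of $M$ lies within a bounded $t^{-1}g(t)$-distance of the points $p_i(t)$. There the claim follows from (c), because each $N_i$ has $R\ge0$.

Since $(\del_t-\Delta)R\ge0$ and $\del_td\mu=-R\,d\mu$, the claim gives $I'\le I/(8t)$ for almost every small $t$. So for small $0<s<t$,
\[
I(t)\le(t/s)^{1/8}I(s)\le Cs^{1/8}.
\]
Letting $s\searrow0$ shows that $R\ge\sigma$ for small $t$. The maximum principle on $M$ preserves this bound at later times.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:4d}]
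Since $m_i\to0$, the difference $r^2(R(g_Z)-R(g_c))$ tends to zero at $z_i$. The lower bound on $R(g_Z)$ therefore forces each cone to have non-negative scalar curvature. By the main existence theorem of \cite{BC23}, every smooth cone over $S^3$ with non-negative scalar curvature is the asymptotic cone of a gradient expander with non-negative scalar curvature. Apply Theorem \ref{thm:main} to these expanders, using (i).
\end{proof}

\end{document}
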